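\documentclass[12pt,leqno]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{{\bf C}}
\newcommand{\OC}{\overline{{\bf C}}}
\newcommand{\R}{{\bf R}}
\newcommand{\N}{{\bf N}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\kap}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf\large A short proof of the sharp rate in the Hilbert\\
lemniscate theorem for a system of continua}\\[3ex]
{\bf Abstract}
\end{center}

A finite union $K$ of disjoint plane continua can be separated from the
level line of height $C/n$ of its Green function by a lemniscate of degree
$n$. This removes the factor $(\log\log n)^2$ from a theorem of
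Andrievskii. The proof rests on Brouwer's fixed point theorem and the
maximum principle. It also shows that the Widom factors of $K$ are bounded.

\section{Introduction and main results}

Throughout, $K=K^1\cup\dots\cup K^\nu$ is a union of pairwise disjoint
compact connected subsets of the complex plane $\C$, none of them a single
point, such that $\Om:=\OC\setminus K$ is connected, where
$\OC:=\C\cup\{\infty\}$. We write $g$ for the Green function of $\Om$ with
pole at $\infty$, put $g:=0$ on $K$, and let
$$
U_s:=\{z:g(z)<s\},\qquad K_s:=\{z:g(z)=s\},\qquad s>0.
$$
For each $s>0$ the Hilbert lemniscate theorem (see \cite[Section 5.5]{ran})
provides a polynomial $p$ with
\begin{equation}\label{1.1}
|p(z)|>\|p\|_K:=\max_K|p|,\qquad z\in\C\setminus U_s.
\end{equation}
The rate of this approximation is measured by
$$
s_n(K):=\inf\{s>0:\ \mbox{(\ref{1.1}) holds for some $p$ with }\deg p\le n\},
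\qquad n\in\N.
$$
The bound $s_n(K)=O(n^{-1}\log n)$ goes back to the work of Siciak
\cite{sic} on Fekete polynomials. Andrievskii \cite[Theorem 1]{and18}
improved it to
\begin{equation}\label{1.2}
s_n(K)=O\left(\frac{(\log\log n)^2}{n}\right)\quad\mbox{as }n\to\infty,
\end{equation}
and obtained $O(1/n)$ when all $K^j$ are closed quasidisks
\cite[Theorem 2]{and18}. We give a short proof of a statement that contains
both results.

\begin{thm}\label{th1}
For every $K$ as above,
\begin{equation}\label{1.3}
s_n(K)=O\left(\frac1n\right)\quad\mbox{as }n\to\infty.
\end{equation}
If $\nu=1$, then $s_n(K)\le 6000/n$ for all $n\in\N$.
\end{thm}

The order in (\ref{1.3}) cannot be improved, even for quasidisks; see
\cite[Theorem 3]{and00}. No attempt is made to optimize the constants.

The same polynomials control the {\it Widom factors}
$$
W_n(K):=\kap(K)^{-n}\min\{\|p\|_K:\ p\mbox{ is monic of degree }n\},
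$$
where $\kap(K)$ is the logarithmic capacity of $K$.

\begin{thm}\label{th2}
For every $K$ as above, the sequence $W_n(K)$ is bounded. If $\nu=1$, then
$W_n(K)\le e^{6000}$ for all $n\in\N$.
\end{thm}

It was known that $W_n(K)=O(\log n)$ in general \cite{and17}, and that
$W_n(K)=O(1)$ under geometric assumptions on $K$ (see
\cite{wid,and16,and17,andnaz}). Whether $W_n(K)$ can be unbounded was asked
by Pommerenke \cite[p.~365]{pom} for $\nu=1$, and by Christiansen, Simon and
Zinchenko \cite[Section 3]{csz} for finite $\nu$; the question is still
recorded as open in \cite[Section 1.3]{lah}. As explained in
\cite[Section 1]{and17}, an example with unbounded Widom factors is
attributed to Wrase in \cite{pom}, but no proof of that claim could be found.
Theorem \ref{th2} rules out such an example.

Following \cite{and16,and18} (see also Totik \cite{tot}), we put the zeros
at a level of height comparable to $1/n$ and share them among the components
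in proportion to the equilibrium measure. The difference lies in the way they
are spaced. In \cite{andnaz,and18} the zeros come in clusters that match
moments of the equilibrium measure, and the errors produced by all the
clusters are added up with the help of distortion theorems. Controlling that
sum is what costs the factor $(\log\log n)^2$ in (\ref{1.2}). We require
instead that the weighted modulus of the polynomial has the same maximum
between any two consecutive zeros. The upper estimate is then automatic, and
the maximum principle reduces the lower estimate to a computation in a single
disk. No moments, distortion theorems or quasiconformal mappings are needed.

Equioscillation is of course a classical device. For sums of translates of
concave kernels on an interval and on a circle it was studied by Fenton
\cite{fen} and by Farkas, Nagy and R\'ev\'esz \cite{fnr}. Our existence
argument is of the kind used for the fair division of an interval \cite{str},
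and the map in it is modeled on that of Nash \cite{nash}. Brouwer's theorem
was applied to a different polynomial approximation problem by Bishop
\cite{bis}. The step that appears to be new is Lemma \ref{lem2}.

We use the notation $a^+:=\max(a,0)$, $\log^+a:=(\log a)^+$ and
$D(w,r):=\{\zeta:|\zeta-w|<r\}$. Area measure is denoted by $\sigma$.

\section{Construction of equioscillating polynomials}

This section deals with one curve and does not involve $K$. Let $m\in\N$,
let $\psi$ be analytic and univalent in the annulus
$$
A:=\{\tau:e^{-20/m}<|\tau|<e^{20/m}\},
$$
and let
\begin{equation}\label{2.1}
L:=\psi(\{|\tau|=1\}),\qquad
u(z):=\frac1{2\pi}\int_0^{2\pi}\log|z-\psi(e^{i\theta})|\,d\theta .
\end{equation}
The potential $u$ is subharmonic in $\C$, harmonic off $L$, and equals
$\log|z|+o(1)$ at $\infty$. By univalence, the difference quotient of $\psi$
is analytic and has no zeros in $A\times A$. Hence the function
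\begin{equation}\label{2.2}
u(\psi(\tau))-\log^+|\tau|=\frac1{2\pi}\int_0^{2\pi}
\log\left|\frac{\psi(\tau)-\psi(e^{i\theta})}{\tau-e^{i\theta}}\right|d\theta
\end{equation}
is harmonic in $A$. In particular, $u$ is continuous in $\C$.

\begin{lem}\label{lem1}
There is a polynomial $p$ of degree $m$, with $m$ distinct zeros on $L$, such
that
$$
V:=mu-\log|p|
$$
is nonnegative in $\OC$ and vanishes somewhere on each of the $m$ arcs into
which the zeros divide $L$.
\end{lem}

\noindent{\bf Proof.}
For $\ell$ in the simplex
$\Delta:=\{\ell\in\R^m:\ell_k\ge0,\ \ell_1+\dots+\ell_m=1\}$ let
$$
\theta_0:=0,\qquad \theta_k:=2\pi(\ell_1+\dots+\ell_k),\qquad
q_\ell(z):=\prod_{k=1}^m\bigl(z-\psi(e^{i\theta_k})\bigr).
$$
Let $b_k=b_k(\ell)$ be the maximum of $|q_\ell|e^{-mu}$ on the arc
$\{\psi(e^{i\theta}):\theta_{k-1}\le\theta\le\theta_k\}$, and let
$b:=\max_kb_k>0$. Each $b_k$ is continuous on $\Delta$, and $b_k=0$ if and
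only if $\ell_k=0$. By Brouwer's theorem, the continuous map of $\Delta$ into
itself given by
$$
\ell_k\mapsto\frac{\ell_k+b-b_k}{1+\sum_{j=1}^m(b-b_j)},\qquad k=1,\dots,m,
$$
has a fixed point $\ell$. At this point choose $k$ with $b_k=b$. Then
$\ell_k>0$, so the $k$-th fixed point equation forces the denominator to be
$1$. Thus $b_1=\dots=b_m=b$, and all $\ell_j$ are positive.

For $p:=q_\ell/b$, the minimum of $V$ on each of the $m$ arcs is $0$. The
function $V:\OC\to(-\infty,+\infty]$ is continuous, and it is harmonic in
$\OC\setminus L$, the point $\infty$ included. By the minimum principle,
$V\ge0$ everywhere.
\hfill$\Box$

\begin{lem}\label{lem2}
The function $V$ of Lemma \ref{lem1} satisfies $V\le c_0:=18^3$ in
$\OC\setminus\psi(A)$.
\end{lem}

\noindent{\bf Proof.}
We work in the coordinate
$$
z=\ga(w):=\psi(e^{-iw/m}),\qquad w\in S:=\{w:|\im w|<20\}.
$$
Note that $\ga(w)=\ga(w')$ exactly when $w-w'$ is a multiple of $2\pi m$. The
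zeros of $p\circ\ga$ are real and simple, and they form a $2\pi m$-periodic
set $Z$. By (\ref{2.2}), the function
$$
h(w):=V(\ga(w))-(\im w)^+,\qquad w\in S,
$$
differs from $-\log|p\circ\ga|$ by a harmonic function. Therefore $h$ is
superharmonic in $S$ and harmonic in $S\setminus Z$, and
$h(w)+\log|w-t|$ is harmonic near $t$ for each $t\in Z$.

Remove unit disks around the zeros, that is, let
$$
N:=\bigcup_{t\in Z}D(t,1),\qquad E:=\OC\setminus\ga(N),\qquad M:=\max_EV.
$$
Since $E\supset\OC\setminus\psi(A)$, it suffices to show that $M\le c_0$. By
the periodicity of $N$,
\begin{equation}\label{2.3}
V(\ga(w))\le M,\qquad w\in S\setminus N.
\end{equation}
In a neighborhood of the compact set $E$ the function $V$ is continuous and
subharmonic. So the value $M$ is attained on $\partial E$, at a point
$\ga(w_0)$ with $w_0\in\partial N$. Thus $D(w_0,1)\cap Z=\emptyset$, there is
$t\in Z$ with $|w_0-t|=1$, and
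\begin{equation}\label{2.4}
h(w_0)\ge M-1.
\end{equation}

We claim that $D(t,16)$ contains a second point of $Z$. Suppose it does not.
Then
$$
H(w):=M-h(w)-\log\frac{|w-t|}{15}
$$
is harmonic in $D(t,16)$, and the circle $|w-t|=15$ does not meet $N$. By
(\ref{2.3}), $H(w)\ge(\im w)^+$ on this circle. Hence $H\ge0$ in $D(t,15)$,
and the mean value property gives $H(t)\ge15/\pi$. By Harnack's inequality,
$$
H(w_0)\ge\frac{15-1}{15+1}\cdot\frac{15}{\pi}>4.
$$
On the other hand, (\ref{2.4}) gives $H(w_0)\le1+\log15<4$. This
contradiction proves the claim.

By Lemma \ref{lem1}, between these two points of $Z$ there is a real $x$ with
$h(x)=0$. Since $|x-t|<16$, we have $D(w_0,1)\subset D(x,18)$. The function
$h+18$ is harmonic in the smaller disk. In the larger one it is
superharmonic, and it is nonnegative because $V\ge0$. Consequently, by
(\ref{2.4}),
\begin{align*}
M\le h(w_0)+18&=\frac1\pi\iint_{D(w_0,1)}(h+18)\,d\sigma\\
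&\le\frac1\pi\iint_{D(x,18)}(h+18)\,d\sigma\le18^2\,(h(x)+18)=c_0.
\end{align*}
\hfill$\Box$

\section{Polynomials for a system of continua}

We need the classical description of $g$ near $K$ (see \cite{wid,ran}). The
function $g$ is continuous in $\C$, and
$g(z)=\log|z|-\log\kap(K)+o(1)$ at $\infty$. Let $2\pi\om_j$ be the period
around $K^j$ of its harmonic conjugate $\tilde g$; then $\om_j>0$ and
$\om_1+\dots+\om_\nu=1$. For a sufficiently small $s_0>0$, the set
$U_{s_0}\setminus K$ is the union of $\nu$ disjoint ring domains, one around
each $K^j$, and $\exp((g+i\tilde g)/\om_j)$ maps the $j$-th of them
conformally onto an annulus. (To see this, map $\Om$ onto a domain bounded by
$\nu$ analytic curves. Across these curves $g$ extends by reflection, with
nonvanishing gradient.) The inverse mappings $\psi_j$ satisfy
\begin{equation}\label{3.1}
g(\psi_j(\tau))=\om_j\log|\tau|,\qquad 1<|\tau|<e^{s_0/\om_j}.
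\end{equation}
Neither $s_n(K)$ nor $W_n(K)$ changes under a dilation, so we may assume that
$\diam(U_{s_0})=1$.

Let $\om:=\min_j\om_j$, $n>\max(2/\om,80/s_0)$ and $s:=40/n$, so that
$2s<s_0$. Rounding each $n\om_j$ up or down, choose integers $m_j$ with
$$
m_1+\dots+m_\nu=n,\qquad |m_j-n\om_j|<1.
$$
Then $m_j\ge n\om_j/2$, that is, $20/m_j\le s/\om_j$. Hence Section 2 applies
with $m=m_j$ and $\psi(\tau)=\psi_j(e^{s/\om_j}\tau)$. By (\ref{3.1}), the
curve $L$ is the $j$-th component of $K_s$, and $\psi(A)\subset U_{2s}$.
Denote the corresponding $u$, $p$, $V$ by $u_j$, $p_j$, $V_j$. Lemmas
\ref{lem1} and \ref{lem2} give
\begin{equation}\label{3.2}
0\le V_j(z)\le c_0,\qquad z\in K_{2s}.
\end{equation}

The potentials $u_j$ are related to $g$ by
\begin{equation}\label{3.3}
\sum_{j=1}^\nu\om_ju_j=\max(g,s)+\log\kap(K)\qquad\mbox{in }\C.
\end{equation}
Indeed, the difference of the two sides is harmonic off $K_s$ and tends to
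$0$ at $\infty$. It is also harmonic near $K_s$, by (\ref{2.2}), because
$\max(g,s)=s+\om_j\log^+|\tau|$ at the point $\psi_j(e^{s/\om_j}\tau)$. So it
vanishes identically.

Since $\diam(U_{s_0})=1$, all $u_j$ are nonpositive on $K_{2s}$, and
(\ref{3.3}) yields
\begin{equation}\label{3.4}
\Bigl|\sum_{j=1}^\nu(m_j-n\om_j)u_j\Bigr|
\le-\frac1\om\sum_{j=1}^\nu\om_ju_j
\le\frac1\om\log\frac1{\kap(K)}=:c_1\qquad\mbox{on }K_{2s}.
\end{equation}

Consider the polynomial
$$
P_n:=\kap(K)^{-n}\,p_1\cdots p_\nu .
$$
It has degree exactly $n$ and its zeros lie on $K_s$, so $\log|P_n|-ng$ is
harmonic in $\{g>s\}$, the point $\infty$ included. By (\ref{3.3}),
$$
\log|P_n|-ng=\sum_{j=1}^\nu(m_j-n\om_j)u_j-\sum_{j=1}^\nu V_j
\qquad\mbox{on }K_{2s}.
$$
From (\ref{3.2}), (\ref{3.4}) and the maximum principle we conclude that
\begin{equation}\label{3.5}
-c_1-\nu c_0\le\log|P_n(z)|-ng(z)\le c_1,\qquad z\in\C\setminus U_{80/n}.
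\end{equation}
In particular,
\begin{equation}\label{3.6}
\|P_n\|_K\le\|P_n\|_{K_{80/n}}\le e^{80+c_1}.
\end{equation}
Put $c_2:=80+2c_1+\nu c_0$.

If $\nu=1$, then $\psi_1$ is the Riemann mapping of $\{|\tau|>1\}$ onto
$\Om$, $\om_1=1$ and $m_1=n$. No restriction on $n$ is needed in this case,
and the left-hand side of (\ref{3.4}) is zero. Thus (\ref{3.5}) and
(\ref{3.6}) hold for all $n\in\N$ with $c_1=0$, and $c_2=5912<6000$.

\medskip
\noindent{\bf Proof of Theorem \ref{th1}.}
If $g(z)>c_2/n$, then by (\ref{3.5}) and (\ref{3.6}),
$$
|P_n(z)|>e^{c_2-c_1-\nu c_0}=e^{80+c_1}\ge\|P_n\|_K.
$$
Hence $s_n(K)\le c_2/n$.
\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{th2}.}
Let $a_n$ be the leading coefficient of $P_n$. Letting $z\to\infty$ in
(\ref{3.5}), we get $|a_n|\kap(K)^n\ge e^{-c_1-\nu c_0}$. Together with
(\ref{3.6}), this gives
$$
W_n(K)\le\frac{\|P_n\|_K}{|a_n|\kap(K)^n}\le e^{c_2}.
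$$
\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{and00}
Andrievskii V. V. (2000)
On the approximation of a continuum by lemniscates,
J. Approx. Theory 105, 292--304.

\bibitem{and16}
Andrievskii V. V. (2016)
Chebyshev polynomials on a system of continua,
Constr. Approx. 43, 217--229.

\bibitem{and17}
Andrievskii V. V. (2017)
On Chebyshev polynomials in the complex plane,
Acta Math. Hungar. 152, 505--524.

\bibitem{and18}
Andrievskii V. V. (2018)
On Hilbert lemniscate theorem for a system of continua,
arXiv:1805.10932.

\bibitem{andnaz}
Andrievskii V. V. and F. Nazarov (2018)
On the Totik--Widom property for a quasidisk,
arXiv:1802.06948.

\bibitem{bis}
Bishop D. L. (2025)
Approximation by polynomials with only real critical points,
arXiv:2501.02145.

\bibitem{csz}
Christiansen J. S., B. Simon and M. Zinchenko (2021)
Widom factors and Szeg\H{o}--Widom asymptotics, a review,
arXiv:2112.06450.

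\bibitem{fnr}
Farkas B., B. Nagy and Sz. Gy. R\'ev\'esz (2015)
A potential theoretic minimax problem on the torus,
arXiv:1512.09169.

\bibitem{fen}
Fenton P. C. (2000)
A min-max theorem for sums of translates of a function,
J. Math. Anal. Appl. 244, 214--222.

\bibitem{lah}
Lahiry S. (2026)
Extremal functions and Widom factors on compact Riemann surfaces,
arXiv:2607.21260.

\bibitem{nash}
Nash J. (1951)
Non-cooperative games,
Ann. of Math. 54, 286--295.

\bibitem{pom}
Pommerenke Ch. (1972)
Problems in complex function theory,
Bull. London Math. Soc. 4, 354--366.

\bibitem{ran}
Ransford T. (1995)
Potential Theory in the Complex Plane,
Cambridge University Press, Cambridge.

\bibitem{sic}
Siciak J. (1967)
Degree of convergence of some sequences in the conformal mapping theory,
Colloq. Math. 16, 49--59.

\bibitem{str}
Stromquist W. (1980)
How to cut a cake fairly,
Amer. Math. Monthly 87, 640--644.

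\bibitem{tot}
Totik V. (2012)
Chebyshev polynomials on a system of curves,
J. Anal. Math. 118, 317--338.

\bibitem{wid}
Widom H. (1969)
Extremal polynomials associated with a system of curves in the complex plane,
Adv. Math. 3, 127--232.

\end{thebibliography}
\end{document}
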